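\documentclass[article,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PL}{\mathrm{PL}_+}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\begin{frontmatter}

\title{Thompson's Groups $F$ and $T$ Are Not Semihyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study normal forms which have the fellow traveler property for both
left and right multiplication, with no restriction on their language or
their length. We give an obstruction to their existence, and deduce that
Thompson's groups $F$ and $T$ are not semihyperbolic, nor even
bicombable. More generally, a finitely generated group of increasing
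piecewise linear homeomorphisms of the interval is semihyperbolic if and
only if it is abelian. We then prove a solvable subgroup theorem: if a
semihyperbolic group acts properly on a locally finite CAT(0) cube
complex, possibly of infinite dimension, then each of its finitely
generated torsion--free solvable subgroups is virtually abelian.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Which solvable groups can occur inside a nonpositively curved group? For
CAT(0) groups only virtually abelian ones can \cite[II.7.8]{BH}. Alonso
and Bridson \cite{AB} introduced a coarse notion of nonpositive curvature,
semihyperbolicity, which covers both CAT(0) groups and biautomatic groups.
Extending a theorem of Gersten and Short \cite{GS}, they showed that
polycyclic subgroups of semihyperbolic groups are virtually abelian. This
says nothing about a solvable group such as $\Z\wr\Z$, all of whose
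polycyclic subgroups are abelian.

The natural test case is Thompson's group $F$ \cite{CFP}. It contains
$\Z\wr\Z$, and yet it has the standard properties of a semihyperbolic
group. It is of type $F_\infty$ \cite{BG} and its Dehn function is
quadratic \cite{Guba}. Its conjugacy problem is solvable, and the
centralizer of each element is a finite product of copies of $F$ and $\Z$
\cite{GubaSapir97}. Is $F$ semihyperbolic? Is Thompson's group $T$?

In this paper we answer both questions in the negative. Our setting resembles
that of Berdinsky, Elder and Kruengthomya \cite{BEK}, who removed the
regularity of the normal form language from the definition of a Cayley
automatic group and argued from the finite--state nature of multiplication
alone. A semihyperbolic group likewise has no word acceptor to which one
could apply the pumping lemma, but multiplication by a fixed element still
involves only finitely many word differences. We apply this finiteness to
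the lamplighter's sweep across the lamps, which is used as a normal form
in \cite[\S~5]{BEK}. We show that one normal form is forced to sweep from
left to right and another from right to left. When the lamps are large,
the two cannot fellow travel.

{\it Contribution and paper outline.}
In Section \ref{sec_prelim} we recall bicombings and commensurated sets.

In Section \ref{sec_obstruction} we introduce the notion of a \emph{rigid
lamp}. In Lemma \ref{lem_sweep} we show that a rigid lamp forces normal
forms to sweep in one direction. In Theorem \ref{thm_main} we conclude
that a group with a rigid lamp is not bicombable.

In Section \ref{sec_pl} we consider piecewise linear groups. In Theorem
\ref{thm_pl} we show that a bicombable group of piecewise linear
homeomorphisms of the circle has abelian point stabilizers. This settles
the questions for $F$ and $T$, see Corollary \ref{cor_FT}, and for all
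finitely generated (f.g.) subgroups of $\PL([0,1])$, see Corollary
\ref{cor_interval}.

In Section \ref{sec_cubes} we consider bicombable groups acting on locally
finite CAT(0) cube complexes. In Theorem \ref{thm_solvable} we show that a
f.g. solvable subgroup in which no nontrivial element has a bounded orbit
is virtually abelian. Neither cocompactness nor finite dimension is
assumed. Section \ref{sec_conclusion} states what remains open.

{\it Related work.}
Guba and Sapir asked whether $F$ is automatic. Belk \cite{Belk} and Hauze
\cite{Hauze} excluded automatic structures over the standard generators
which are, respectively, geodesic and geodesic up to an additive constant.
Those results concern one--sided multiplication; ours concerns two--sided
multiplication, but allows arbitrary generators, lengths and languages. In
the positive direction, Funar and Kapoudjian \cite{FK} showed that $T$ is
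asynchronously combable, Migliorini \cite{Mig} that its Dehn function is
quadratic, and Weis \cite{Weis} that the higher Dehn functions of
Thompson's groups are polynomially bounded.

Several of our tools are known. Lemma \ref{lem_cosets} is the argument of
Gersten and Short for the quasiconvexity of centralizers \cite{GS}, see
also \cite{AB}. For commensurated sets we follow Cornulier \cite{Cor13}.
The one used in Section \ref{sec_pl} comes from \cite{Cor21,LMT}, and the
commuting conjugates there are found by the argument of Brin and Squier
\cite{BS}, see also \cite{GubaSapir99}. The translation homomorphisms of
Section \ref{sec_cubes} are of the kind used to study abelian and
polycyclic groups in \cite{Cor13,Gen}.

\section{Bicombings and Commensurated Sets}
\label{sec_prelim}

Let $G$ be a group with a finite symmetric generating set $S$. We denote
the word length by $|g|$, the word metric by $d(x,y)=|x^{-1}y|$ and the
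centralizer of $u\in G$ by $C(u)$.

\begin{definition}[Bicombable groups]
\label{def_bicombing}
A bicombing of $G$ with constant $K$ assigns to each pair $x,y\in G$ a
sequence $\gamma_{x,y}(0),\gamma_{x,y}(1),\dots$ in $G$ which starts at
$x$, is eventually equal to $y$ and has consecutive terms at distance at
most $K$. It is required that for all $g,x,y,x',y'\in G$ and
$n\geqslant 0$:
\begin{itemize}
\item $\gamma_{gx,gy}(n)=g\gamma_{x,y}(n)$;
\item $d\left(\gamma_{x,y}(n),\gamma_{x',y'}(n)\right)\leqslant
K\left(d(x,x')+d(y,y')+1\right)$.
\end{itemize}
We say that $G$ is bicombable if it has a bicombing.
\end{definition}

A normal form over $S$ with the two--sided fellow traveler property gives
a bicombing: $\gamma_{x,y}$ is the path from $x$ which spells the normal
form of $x^{-1}y$. A group is \emph{semihyperbolic} if it has a bicombing
by uniform quasigeodesics \cite{AB}. We never use the quasigeodesic
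condition.

\begin{lemma}
\label{lem_cosets}
Let $\gamma$ be a bicombing of $G$ and let $u\in G$. The points of all the
paths $\gamma_{1,u^L}$, $L\geqslant 0$, lie in finitely many right cosets
of $C(u)$.
\end{lemma}
\begin{proof}
If $m=\gamma_{1,u^L}(n)$, then $um=\gamma_{u,u^{L+1}}(n)$. Therefore
$|m^{-1}um|\leqslant K(2|u|+1)$, so the word difference $m^{-1}um$ takes
finitely many values. Its value determines the coset $C(u)m$.
\end{proof}

Let $G$ act on a set $\Omega$. A subset $D\subseteq\Omega$ is
\emph{commensurated} if the symmetric difference $gD\sd D$ is finite for
every $g\in G$. Putting $c=\max_{s\in S}|sD\sd D|$, we have
\begin{equation}
\label{eq_lip}
|xD\sd yD|\leqslant c\,d(x,y)\quad\text{for all }x,y\in G.
\end{equation}
We say that an orbit is \emph{cut} if it meets both $D$ and
$\Omega\setminus D$. A f.g. subgroup of $G$ has only finitely many cut
orbits, since each of them meets $sD\sd D$ for one of its generators $s$.
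For the same reason, along an infinite orbit $(g^n\omega)_{n\in\Z}$ of an
element $g$, membership in $D$ is eventually constant at each end. We call
such an orbit \emph{transverse} if one end lies in $D$ and the other in
$\Omega\setminus D$.

An element $g$ has finitely many transverse orbits. They do not change
when $D$ is replaced by a translate, so $C(g)$ permutes them.

\section{An Obstruction to Bicombability}
\label{sec_obstruction}

Throughout this section $G$ is a f.g. group which acts on $\Omega$ and
commensurates $D$. For $a,t\in G$ and $i\in\Z$ we put $a_i=t^iat^{-i}$.

\subsection{Rigid Lamps}

\begin{definition}[Rigid lamp]
\label{def_lamp}
A triple $(a,t,\omega)\in G\times G\times\Omega$ is a rigid lamp if:
\begin{enumerate}[(a)]
\item the elements $a_i$, $i\in\Z$, commute with each other, and
$a_i\omega=\omega$ for all $i\neq 0$;
\item $a^k\omega\in D$ and $a^{-k}\omega\notin D$ for all sufficiently
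large $k$;
\item whenever $g\in G$ fixes $t^{-1}\omega$, $\omega$ and $t\omega$, and
sends $a\omega$ to $t^\delta a\omega$ with $\delta\in\Z$, we have
$\delta=0$.
\end{enumerate}
\end{definition}

If $(a,t,\omega)$ is a rigid lamp, then so is $(a,t^{-1},\omega)$. Let us
fix a rigid lamp and put $\omega_{i,k}=t^ia^k\omega$. By (a),
\begin{equation}
\label{eq_action}
t\omega_{i,k}=\omega_{i+1,k},\qquad
a_i\omega_{i,k}=\omega_{i,k+1},\qquad
a_j\omega_{i,k}=\omega_{i,k}\ \text{ for }j\neq i.
\end{equation}
By (b) the orbit of $\omega$ under $a$ is infinite. Together with
\eqref{eq_action} this shows that the points $\omega_{i,k}$ are pairwise
distinct. So the sets $\{\omega_{i,k}\,|\,i\in\Z\}$ are distinct orbits of
$t$, and only finitely many of them are cut. Using (b) again, we find
$k_0\geqslant 1$ such that
\begin{equation}
\label{eq_k0}
\omega_{i,k}\in D\ \text{ and }\ \omega_{i,-k}\notin D
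\quad\text{for all }i\in\Z\text{ and }k\geqslant k_0.
\end{equation}
The same $k_0$ serves for $(a,t^{-1},\omega)$.

Let $W>2k_0$ be an integer, and put
\[
M=\{k_0,k_0+1,\dots,W-k_0\},\qquad u=a^Wt.
\]
For $k\in M$, it follows from \eqref{eq_action} that
$u^j\omega_{0,k}=\omega_{j,k}$ if $j\geqslant 0$, and
$u^j\omega_{0,k}=\omega_{j,k-W}$ if $j<0$. Therefore, by \eqref{eq_k0},
\begin{equation}
\label{eq_halfline}
u^j\omega_{0,k}\in D\iff j\geqslant 0\qquad(k\in M).
\end{equation}
The element $u^L=a_0^Wa_1^W\cdots a_{L-1}^Wt^L$ raises the lamps
$0,\dots,L-1$ by $W$. The next lemma says that its normal form must do so
from left to right, up to an error which does not depend on $L$.

\begin{lemma}[Normal forms sweep]
\label{lem_sweep}
Let $\gamma$ be a bicombing of $G$. For every $W>2k_0$ there is an integer
$B\geqslant 0$ with the following property. For every $L\geqslant 0$ and
every point $m$ of $\gamma_{1,u^L}$ there is $p\in\Z$ such that for all
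$i\geqslant 0$ and $k\in M$:
\[
\omega_{i,k}\notin mD\ \text{ if }i<p-B,\qquad
\omega_{i,k}\in mD\ \text{ if }i>p+B.
\]
\end{lemma}
\begin{proof}
Let $C_0\leqslant C(u)$ be the subgroup which preserves each transverse
orbit of $u$. It has finite index in $C(u)$. By \eqref{eq_halfline}, the
orbit of $\omega_{0,k}$ under $u$ is transverse for every $k\in M$. An
element $z\in C_0$ commutes with $u$, so it acts on this orbit as a power
$u^{\psi_k(z)}$.

We claim that $\psi_k(z)$ does not depend on $k$. Let $k,k+1\in M$, and
put $\delta=\psi_{k+1}(z)-\psi_k(z)$ and $z'=u^{-\psi_k(z)}z$. Then $z'$
fixes $\omega_{j,k}$ for all $j\geqslant 0$, and it sends $\omega_{j,k+1}$
to $\omega_{j+\delta,k+1}$ for all $j\geqslant|\delta|$. Take
$j=|\delta|+1$ and $y=a_0^ka_1^k\cdots a_{2j}^kt^j$. By \eqref{eq_action},
\[
y\omega_{e,l}=\omega_{j+e,k+l}\quad\text{for all }|e|\leqslant j
\text{ and }l\in\Z.
\]
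Hence $y^{-1}z'y$ fixes $\omega_{-1,0}$, $\omega_{0,0}$ and
$\omega_{1,0}$, and sends $\omega_{0,1}$ to $\omega_{\delta,1}$. Condition
(c) gives $\delta=0$, which proves the claim. We denote the common value
by $\psi(z)$.

By Lemma \ref{lem_cosets}, there is a finite set $Y\subseteq G$ such that
all the paths $\gamma_{1,u^L}$ lie in $C_0Y$. The sets $xD\sd D$,
$x\in Y$, are finite. So by \eqref{eq_halfline} there is $B$ such that for
all $x\in Y$, $k\in M$ and $|j|>B$ we have $u^j\omega_{0,k}\in xD$ if and
only if $j>0$.

Now let $m=zx$ with $z\in C_0$ and $x\in Y$, and put $p=\psi(z)$. For
$i\geqslant 0$ and $k\in M$ we have
$z^{-1}\omega_{i,k}=u^{i-p}\omega_{0,k}$. Thus $\omega_{i,k}\in mD$ if and
only if $u^{i-p}\omega_{0,k}\in xD$, and the lemma follows.
\end{proof}

\subsection{Two Opposite Sweeps}

\begin{theorem}[Rigid lamps obstruct bicombings]
\label{thm_main}
A finitely generated group which has a rigid lamp, for some action with a
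commensurated subset, is not bicombable.
\end{theorem}
\begin{proof}
Let $(a,t,\omega)$ be a rigid lamp, and suppose that $\gamma$ is a
bicombing with constant $K$. First we choose $W>2k_0$ so large that
\begin{equation}
\label{eq_W}
|M|>9cK|t|.
\end{equation}
Let $u=a^Wt$ and $v=a^Wt^{-1}$. Let $B$ be a constant for which Lemma
\ref{lem_sweep} holds for both $(a,t,\omega)$ and $(a,t^{-1},\omega)$.
Then we choose a multiple $L$ of $3$ with $L>12B+6cK$.

Put $x=a_0^Wa_1^W\cdots a_{L-1}^W$. Since the $a_i$ commute, we have
$u^L=xt^L$ and $t^{L-1}v^L=xt^{-1}$. We compare the two paths
\[
\alpha=\gamma_{1,u^L}=\gamma_{1,\,xt^L},\qquad
\beta=t^{L-1}\gamma_{1,v^L}=\gamma_{t^{L-1},\,xt^{-1}}.
\]
Their initial points are at distance at most $(L-1)|t|$, and their
terminal points at distance at most $(L+1)|t|$. By Definition
\ref{def_bicombing} and \eqref{eq_lip},
\begin{equation}
\label{eq_upper}
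|\alpha(n)D\sd\beta(n)D|\leqslant cK(2L|t|+1)\leqslant 3cK|t|L
\quad\text{for all }n.
\end{equation}

Let $R=\{\omega_{i,k}\,|\,0\leqslant i<L,\ k\in M\}$. We denote by $R^-$
and $R^+$ the parts of $R$ with $i<L/3$ and $i\geqslant 2L/3$,
respectively. By \eqref{eq_halfline}, $R\subseteq D$ and
$R\cap u^LD=\varnothing$. So the number $|R\cap\alpha(n)D|$ goes from
$L|M|$ to $0$, and by \eqref{eq_lip} it changes by at most $cK$ at each
step. Hence there is $n$ for which $m=\alpha(n)$ satisfies
\begin{equation}
\label{eq_half}
\tfrac12L|M|-cK\leqslant|R\cap mD|\leqslant\tfrac12L|M|+cK.
\end{equation}

Let $p$ be given by Lemma \ref{lem_sweep} for this point $m$. If $R^-$
meets $mD$, then $p-B<L/3$. So $mD$ contains all points of $R$ with
$i\geqslant L/3+2B$, and $|R\cap mD|\geqslant(2L/3-2B)|M|$. If $R^+$ is
not contained in $mD$, then $p+B\geqslant 2L/3$. So $mD$ contains no point
of $R$ with $i<2L/3-2B$, and $|R\cap mD|\leqslant(L/3+2B)|M|$. By the
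choice of $L$, each of these bounds contradicts \eqref{eq_half}. Therefore
\begin{equation}
\label{eq_m}
R^-\cap mD=\varnothing\quad\text{and}\quad R^+\subseteq mD.
\end{equation}

Now let $m'=\beta(n)=t^{L-1}m''$, where $m''=\gamma_{1,v^L}(n)$. We have
$\omega_{i,k}\in m'D$ if and only if
$(t^{-1})^{L-1-i}a^k\omega\in m''D$. Applying Lemma \ref{lem_sweep} to
$(a,t^{-1},\omega)$ and $m''$, we obtain $q\in\Z$ such that for
$\omega_{i,k}\in R$:
\[
\omega_{i,k}\in m'D\ \text{ if }i<q-B,\qquad
\omega_{i,k}\notin m'D\ \text{ if }i>q+B.
\]
Recall that $L/6>B$. If $q\geqslant L/2$, then $R^-\subseteq m'D$. If
$q<L/2$, then $R^+\cap m'D=\varnothing$. By \eqref{eq_m}, the set
$mD\sd m'D$ contains $R^-$ in the first case and $R^+$ in the second. So
it has at least $L|M|/3$ elements. By \eqref{eq_W}, this contradicts
\eqref{eq_upper}.
\end{proof}

\begin{remark}
The order of the choices matters. We have no control over how $B$ depends
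on $W$. None is needed, since $W$ is chosen from $c$, $K$, $|t|$ and $k_0$
alone and $L$ is chosen last.
\end{remark}

\section{Piecewise Linear Groups}
\label{sec_pl}

We denote by $\PL(S^1)$ the group of orientation--preserving piecewise
linear homeomorphisms of $S^1=\mathbb{R}/\Z$ with finitely many
breakpoints. The stabilizer of $0$ is $\PL([0,1])$. The slopes and
breakpoints are arbitrary.

\begin{theorem}[Abelian point stabilizers]
\label{thm_pl}
If a finitely generated group $G\leqslant\PL(S^1)$ is bicombable, then the
stabilizer in $G$ of every point of $S^1$ is abelian.
\end{theorem}
\begin{proof}
Let $J_g(p)=g'_+(p)/g'_-(p)$ be the ratio of the one--sided slopes of $g$
at $p$. By the chain rule, $G$ acts on
$\Omega=S^1\times\mathbb{R}_{>0}$ by $g(p,r)=(gp,\,rJ_g(p))$. Since
$J_g(p)=1$ for all but finitely many $p$, the set $D=S^1\times\{1\}$ is
commensurated.

Suppose that two elements of $G$ have a common fixed point and do not
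commute. Let $H$ be the subgroup which they generate. We cut the circle at
that point and regard $H$ as acting on an interval. By Theorem
\ref{thm_main}, it is enough to construct a rigid lamp.

The set of points moved by $H$ has finitely many components, each an open
interval preserved by $H$. An element of $[H,H]$ has slope $1$ at both
ends of each component, so it is the identity near these ends. Choose
$a\in[H,H]$, $a\neq 1$, which acts nontrivially on as few components as
possible. Let $I$ be one of them, and let $[r,s]\subset I$ contain all
points of $I$ moved by $a$. The supremum of the orbit $Hr$ is fixed by
$H$, so it is the right end of $I$. Hence $tr>s$ for some $t\in H$.

The intervals $t^i[r,s]$, $i\in\Z$, are pairwise disjoint. So for
$i\neq 0$ the commutator $[a,a_i]$ acts trivially on $I$. It also acts
trivially on every component on which $a$ does. By the choice of $a$, we
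get $[a,a_i]=1$. Thus all the $a_i$ commute. Moreover, for $i\neq 0$ the
element $a_i$ is the identity on a neighbourhood of $[r,s]$. So condition
(a) holds for every $\omega=(p,1)$ with $p\in[r,s]$.

Let $U\subset[r,s]$ be a component of the set of points moved by $a$. The
slope of $a$ is greater than $1$ at one end of $U$ and less than $1$ at
the other. Therefore $\prod_{p\in U}J_a(p)\neq 1$, and there is an orbit
of $a$ in $U$ over which the product of the values of $J_a$ is some
$\lambda\neq 1$. Choose $p$ in this orbit such that $J_a(a^kp)=1$ for all
$k\geqslant 0$, and put $\omega=(p,1)$. For large $k$ we have
$a^k\omega=(a^kp,1)$ and $a^{-k}\omega=(a^{-k}p,\lambda^{-1})$. So
condition (b) holds.

Finally, the point $ap$ lies in one of the two intervals $(t^{-1}p,p)$ and
$(p,tp)$ of $I$. We denote this interval by $Q$. If $g\in G$ fixes
$t^{-1}\omega$, $\omega$ and $t\omega$, then it fixes the ends of $Q$. It
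preserves orientation, so $gQ=Q$. For $\delta\neq 0$ the point
$t^\delta ap$ lies in $t^\delta Q$, which is disjoint from $Q$. So
condition (c) holds.
\end{proof}

We recall that $T\leqslant\PL(S^1)$ consists of the elements which
preserve the dyadic rationals, have dyadic breakpoints and have slopes in
$2^{\Z}$. The group $F$ is the stabilizer of $0$ in $T$. Both groups are
finitely generated, and $F$ is not abelian \cite{CFP}. So Theorem
\ref{thm_pl} gives the following.

\begin{corollary}[Thompson's groups]
\label{cor_FT}
The groups $F$ and $T$ are not bicombable. In particular, they are not
semihyperbolic.
\end{corollary}

\begin{corollary}[Groups acting on the interval]
\label{cor_interval}
For a finitely generated group $G\leqslant\PL([0,1])$ the following are
equivalent: $G$ is semihyperbolic; $G$ is bicombable; $G$ is abelian.
\end{corollary}
\begin{proof}
If $G$ is bicombable, then it is abelian by Theorem \ref{thm_pl}, since it
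fixes $0$. A f.g. abelian group is semihyperbolic \cite{AB}, and a
semihyperbolic group is bicombable.
\end{proof}

\begin{remark}
Theorem \ref{thm_pl} applies in the same way to the Higman--Thompson
groups $F_n$ and $T_n$, to Stein's groups with several slopes on the
interval and the circle \cite{Stein}, and to Cleary's golden ratio group
\cite{Cleary}. No description of the word metric is required; the only
lower bound for it that we use is \eqref{eq_lip}.
\end{remark}

\section{Groups Acting on Cube Complexes}
\label{sec_cubes}

In this section a f.g. group $G$ acts by cubical automorphisms on a
locally finite CAT(0) cube complex $X$. We regard half--spaces as sets of
vertices. Let $\Omega$ be the set of all half--spaces, and let $D$ be the
set of those containing a fixed vertex $o$. Only finitely many
half--spaces separate two given vertices, so $D$ is commensurated.

\subsection{Abelian Subgroups}

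We say that $z\in G$ \emph{skewers} $h\in\Omega$ if $h\subsetneq z^nh$ for
some $n\neq 0$. By the finiteness just mentioned, the chain
$(z^{nk}h)_{k\in\Z}$ then has empty intersection, and its union contains
every vertex. In particular, the orbit of $h$ under $z$ is transverse.

\begin{lemma}
\label{lem_skewer}
An element $z\in G$ with unbounded orbits in $X$ skewers some half--space.
\end{lemma}
\begin{proof}
We use the following standard fact about normal cube paths \cite{NR}. Let
$y\neq o$ be a vertex. Among the half--spaces which contain $y$ but not
$o$, the maximal ones are dual to the edges at $o$ of a single cube.
Replacing $o$ by the opposite vertex of this cube removes exactly these
half--spaces from the collection. So if every chain in the collection has
at most $r$ members, then $y$ is reached from $o$ by crossing at most $r$
cubes.

Let $r$ be the number of cut orbits of $z$. A half--space which contains
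$z^jo$ but not $o$ lies in one of them. If $z$ skewers nothing, then a
chain contains at most one member of each orbit. So every vertex $z^jo$ is
reached from $o$ by crossing at most $r$ cubes. As $X$ is locally finite,
the orbit of $o$ is finite.
\end{proof}

Let $A\leqslant G$ be abelian. We denote by $\Phi(A)$ the set of
$A$--orbits of half--spaces which are skewered by some element of $A$. The
normalizer of $A$ acts on $\Phi(A)$.

Let $O\in\Phi(A)$, and let $z\in A$ skewer a member of $O$. Then $z$
skewers every member of $O$, so $O$ is a union of finitely many orbits of
$z$. The group $A_O$ of permutations of $O$ induced by $A$ is abelian and
transitive, hence simply transitive. So it contains the infinite cyclic
group generated by $z$ with finite index. Factoring out the finite torsion
subgroup of $A_O$, we obtain a surjection
\[
\varphi_O:A\rightarrow\Z,
\]
which is unique up to sign.

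An element $y\in A$ skewers the members of $O$ if and only if
$\varphi_O(y)\neq 0$. Indeed, if $\varphi_O(y)=0$, then $y$ has finite
order in $A_O$; otherwise $\langle y\rangle$ and $\langle z\rangle$ have
commensurable images in $A_O$. Since $y$ has finitely many transverse
orbits, we have $\varphi_O(y)\neq 0$ for only finitely many $O\in\Phi(A)$.

\begin{lemma}
\label{lem_periodic}
Suppose that $G$ is bicombable and that $t\in G$ normalizes an abelian
subgroup $A$. Then every orbit of $t$ in $\Phi(A)$ is finite.
\end{lemma}
\begin{proof}
Suppose that $O\in\Phi(A)$ has an infinite orbit. Choose $h\in O$ and
$z\in A$ with $h\subsetneq zh$. We have
$\varphi_O(t^izt^{-i})=\pm\varphi_{t^{-i}O}(z)$, and this is zero for all
but finitely many $i$. After replacing $t$ by a power, we may assume that
it is zero for all $i\neq 0$. Let $a=z^e$, where $e$ is the order of the
torsion subgroup of $A_O$. We show that $(a,t,h)$ is a rigid lamp, which
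contradicts Theorem \ref{thm_main}.

The elements $a_i$ lie in $A$, and for $i\neq 0$ they act trivially on
$O$. This gives (a). Condition (b) follows from $h\subsetneq ah$. To
verify (c), suppose that $gh=h$ and $g(ah)=t^\delta ah$ with
$\delta\neq 0$. Applying $g$ to $h\subset ah$, we get
$h\subset t^\delta ah$. The element $a_\delta$ fixes $h$, so applying
$a_\delta^{-n}$ we get $h\subset t^\delta a^{1-n}h$ for all
$n\geqslant 0$. This is impossible, because the half--spaces $a^{1-n}h$
have empty intersection.
\end{proof}

\subsection{Solvable Subgroups}

We need an elementary fact about solvable permutation groups.

\begin{lemma}
\label{lem_perm}
Let a f.g. solvable group $H$ act on a set so that every orbit of every
element is finite. Then every orbit of $H$ is finite.
\end{lemma}
\begin{proof}
We may assume that the action is transitive and $H\neq 1$, and we use
induction on the derived length. Let $N$ be the last nontrivial term of
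the derived series. By induction applied to $H/N$, there are finitely many
$N$--orbits. Let $Y=Ny$ be one of them. Its stabilizer $H_1$ has finite
index in $H$, so it is finitely generated. Moreover, $H_1=NP$, where $P$
is the stabilizer of $y$.

We identify $Y$ with the abelian group $\bar N=N/(N\cap P)$. This is a
torsion group, because elements of $N$ have finite orbits. The group $P$
acts on $Y=\bar N$ by conjugation, through the f.g. group
$P/(N\cap P)\cong H_1/N$. By induction, its orbits are finite.

Write a finite generating set of $H_1$ as $n_1p_1,\dots,n_rp_r$ with
$n_j\in N$ and $p_j\in P$. The $P$--orbits of the images of
$n_1,\dots,n_r$ generate a finite subgroup of $\bar N$. As a subset of $Y$
it is invariant under $P$ and under each $n_j$, hence under $H_1$. So it
equals $Y$, and $Y$ is finite.
\end{proof}

\begin{theorem}[Solvable subgroup theorem]
\label{thm_solvable}
Let a bicombable group $G$ act on a locally finite CAT(0) cube complex.
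Let $H\leqslant G$ be a f.g. solvable subgroup in which no nontrivial
element has a bounded orbit. Then $H$ is virtually abelian. In particular,
if the action is proper, then every f.g. torsion--free solvable subgroup
of $G$ is virtually abelian.
\end{theorem}
\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $H$, and let
$E\subseteq\Omega$ be the union of the members of $\Phi(A)$. Every
$H$--orbit in $E$ is cut, since it contains a transverse orbit of some
element. So $H$ has finitely many orbits in $E$, and therefore in
$\Phi(A)$. By Lemmas \ref{lem_periodic} and \ref{lem_perm}, each of its
orbits in $\Phi(A)$ is finite. Thus $\Phi(A)$ is finite. By Lemma
\ref{lem_skewer}, for every $y\in A$, $y\neq 1$, there is $O\in\Phi(A)$
with $\varphi_O(y)\neq 0$. In particular, $A$ acts faithfully on $E$.

Let us show that $H$ acts faithfully on $E$. If the kernel is nontrivial,
let $N$ be the last nontrivial term of its derived series. Then $N$ is an
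abelian normal subgroup of $H$ with $N\cap A=1$, so $[N,A]=1$. Hence $NA$
is an abelian normal subgroup which properly contains $A$, a
contradiction.

The group $H$ permutes the finitely many homomorphisms $\pm\varphi_O$ by
conjugation. Let $H_1$ be the subgroup of finite index which preserves
each $O\in\Phi(A)$ and fixes each $\varphi_O$. These homomorphisms
separate the points of $A$, so $H_1$ centralizes $A$. A permutation of $O$
which commutes with the transitive abelian group $A_O$ belongs to $A_O$.
Therefore $H_1$ embeds in the abelian group $\prod_{O\in\Phi(A)}A_O$.

If the action is proper, then an element with a bounded orbit has finite
order. This gives the last statement.
\end{proof}

\subsection{Examples}

Farley showed that the diagram groups of finite semigroup presentations
\cite{Farley03} and Thompson's groups $T$ and $V$ \cite{Farley05} act
properly on locally finite CAT(0) cube complexes. Since $\Z\wr\Z$ is
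torsion--free and solvable, but not virtually abelian, Theorem
\ref{thm_solvable} gives the following.

\begin{corollary}
\label{cor_maps}
Let $\Gamma$ be $V$ or a diagram group of a finite semigroup presentation.
Suppose that a f.g. group $G$ has a homomorphism to $\Gamma$ which is
injective on some subgroup isomorphic to $\Z\wr\Z$. Then $G$ is not
bicombable.
\end{corollary}

The group $F$ contains $\Z\wr\Z$ \cite{GubaSapir99}. So Corollary
\ref{cor_maps} gives a second proof of Corollary \ref{cor_FT}, and applies
to every f.g. group $G$ with $F\leqslant G\leqslant V$. It also applies to
the braided Thompson group of Brin and Dehornoy \cite{Brin,Deh}, whose
projection to $V$ is injective on the copy of $F$ formed by the unbraided
diagrams.

\section{Conclusion}
\label{sec_conclusion}

We showed that a rigid lamp is incompatible with two--sided fellow
traveling, whatever the language of normal forms. It follows that $F$ and
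$T$ are not semihyperbolic. We also determined the semihyperbolic
subgroups of $\PL([0,1])$, and proved a solvable subgroup theorem for
semihyperbolic groups acting properly on locally finite CAT(0) cube
complexes.

We have not proved the solvable subgroup theorem for all semihyperbolic
groups. Our argument needs a commensurated set, so it does not decide
whether $\Z\wr\Z$ embeds in some semihyperbolic group without such a
structure. It also needs lamps of infinite order, in order to satisfy
\eqref{eq_W}, so it leaves open the case of $\Z_2\wr\Z$.

\begin{thebibliography}{99}

\bibitem{AB} J.~M. Alonso, M.~R. Bridson, Semihyperbolic groups, Proc.
London Math. Soc. (3) 70 (1995) 56--114.

\bibitem{Belk} J.~Belk, Thompson's group $F$, Ph.D. thesis, Cornell
University, 2004, arXiv:0708.3609.

\bibitem{BEK} D.~Berdinsky, M.~Elder, P.~Kruengthomya, Cayley
polynomial--time computable groups, Inform. and Comput. 288 (2022).

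\bibitem{BH} M.~R. Bridson, A.~Haefliger, Metric Spaces of Non-Positive
Curvature, Springer, 1999.

\bibitem{Brin} M.~G. Brin, The algebra of strand splitting. I. A braided
version of Thompson's group $V$, J. Group Theory 10 (2007) 757--788.

\bibitem{BS} M.~G. Brin, C.~C. Squier, Groups of piecewise linear
homeomorphisms of the real line, Invent. Math. 79 (1985) 485--498.

\bibitem{BG} K.~S. Brown, R.~Geoghegan, An infinite-dimensional
torsion-free $FP_\infty$ group, Invent. Math. 77 (1984) 367--381.

\bibitem{CFP} J.~W. Cannon, W.~J. Floyd, W.~R. Parry, Introductory notes
on Richard Thompson's groups, Enseign. Math. 42 (1996) 215--256.

\bibitem{Cleary} S.~Cleary, Regular subdivision in
$\Z[\frac{1+\sqrt5}{2}]$, Illinois J. Math. 44 (2000) 453--464.

\bibitem{Cor13} Y.~Cornulier, Group actions with commensurated subsets,
wallings and cubings, arXiv:1302.5982.

\bibitem{Cor21} Y.~Cornulier, Commensurating actions for groups of
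piecewise continuous transformations, Ann. H. Lebesgue 4 (2021).

\bibitem{Deh} P.~Dehornoy, The group of parenthesized braids, Adv. Math.
205 (2006) 354--409.

\bibitem{Farley03} D.~S. Farley, Finiteness and CAT(0) properties of
diagram groups, Topology 42 (2003) 1065--1082.

\bibitem{Farley05} D.~S. Farley, Actions of picture groups on CAT(0)
cubical complexes, Geom. Dedicata 110 (2005) 221--242.

\bibitem{FK} L.~Funar, C.~Kapoudjian, The braided Ptolemy--Thompson group
is asynchronously combable, Comment. Math. Helv. 86 (2011) 707--768.

\bibitem{Gen} A.~Genevois, A cubical flat torus theorem and some of its
applications, preprint, 2019.

\bibitem{GS} S.~M. Gersten, H.~B. Short, Rational subgroups of biautomatic
groups, Ann. of Math. 134 (1991) 125--158.

\bibitem{Guba} V.~S. Guba, The Dehn function of Richard Thompson's group
$F$ is quadratic, Invent. Math. 163 (2006) 313--342.

\bibitem{GubaSapir97} V.~S. Guba, M.~V. Sapir, Diagram groups, Mem. Amer.
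Math. Soc. 130 (1997), no.~620.

\bibitem{GubaSapir99} V.~S. Guba, M.~V. Sapir, On subgroups of
R.~Thompson's group $F$ and other diagram groups, Sb. Math. 190 (1999)
1077--1130.

\bibitem{Hauze} J.~Hauze, Restrictions on potential automatic structures
on Thompson's group $F$, Ph.D. thesis, Binghamton University, 2017,
arXiv:1801.01965.

\bibitem{LMT} Y.~Lodha, N.~Matte Bon, M.~Triestino, Property FW,
differentiable structures and smoothability of singular actions, J. Topol.
13 (2020).

\bibitem{Mig} M.~Migliorini, Thompson's group $T$ has quadratic Dehn
function, Forum Math. Sigma 13 (2025).

\bibitem{NR} G.~A. Niblo, L.~D. Reeves, The geometry of cube complexes and
the complexity of their fundamental groups, Topology 37 (1998) 621--633.

\bibitem{Stein} M.~Stein, Groups of piecewise linear homeomorphisms,
Trans. Amer. Math. Soc. 332 (1992) 477--514.

\bibitem{Weis} J.~Weis, Polynomial filling functions of sublevel sets in
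CAT(0) cube complexes, arXiv:2610.06276.

\end{thebibliography}

\end{document}
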